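\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Wigner--Dyson Oscillations for a Scale-Dependent Level Repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the large distance form of the level correlations for a class of convex pair repulsions in which the Dyson index depends on the scale and need not have a limit. Every harmonic of every correlation function is a product of constant amplitudes and explicit Debye--Waller factors. The same factor gives the smooth part of the two-point function. The replica symmetric and replica symmetry breaking terms of the Gaussian unitary ensemble are the simplest case.
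\end{abstract}

\maketitle

\section{Introduction}

At large separation the level correlations of a random matrix have a smooth tail, which perturbation theory finds, and oscillating terms, which it misses. Andreev and Altshuler \cite{AA} traced the oscillations to a second saddle point of the supersymmetric $\sigma$-model. They found that in a disordered metal a single function, a spectral determinant, governs both parts. Kamenev and M\'ezard \cite{KM} obtained the oscillations of the Gaussian unitary ensemble (GUE) from saddle points which break replica symmetry. Their method was extended to the other Dyson classes \cite{KM2}, criticized for its analytic continuation \cite{Zirn}, and recast in exact form for the unitary class \cite{Kanz}. For a general Dyson index $\beta$, Gangardt and Kamenev \cite{GK} found that the $l$-th saddle point gives a harmonic $\cos(2\pi ly)/y^{4l^2/\beta}$, as Haldane and Forrester had predicted \cite{Haldane,Forr}.

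Proofs for general $\beta$ are very recent. Qu and Valk\'o \cite{QV} and Dumaz and Malvy \cite{DM} bounded the decay of correlations of the Sine$_\beta$ process. Assiotis \cite{Ass} proved the leading term of its two-point function, with the amplitude, and listed the full expansion and the higher correlation functions as open. Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} proved Fisher--Hartwig asymptotics for the circular ensemble, and announce expansions for Sine$_\beta$ in a companion manuscript. These works start from a matrix model or its scaling limit, so they need an exactly logarithmic interaction.

The effective repulsion between levels need not have that form. In plasma models of disordered conductors it changes with the energy scale \cite{plasma}. One can then try the harmonic approximation around equally spaced levels \cite{harm}, but this is a low temperature approximation. Moreover, the oscillating terms can be far smaller than the error in a central limit theorem. We show here that, for convex repulsions of logarithmic type, the harmonic approximation gives each harmonic exactly, up to a constant factor, at every temperature.

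Let $W$ be smooth on $(0,\infty)$, and define the running Dyson index $b(x)=x^2W''(x)$. Our only assumption is
\begin{equation}
b(x)\ge c_0>0,\qquad |(x\partial_x)^k b(x)|\le C_{k,\eps}(1+x)^\eps\quad\text{for all }k\ge0,\ \eps>0 .
\label{hyp}
\end{equation}
We put $N$ levels on a circle of length $N$, with weight $e^{-H}$ and $H=\sum_{i<j}W_N(x_i-x_j)$. Here $W_N$ is the even $N$-periodic function with $W_N''(x)=\sum_{n\in\Z}W''(|x+nN|)$ for $x\notin N\Z$. The $m$-point correlation function is denoted by $\rho_m$. The choice $b\equiv\beta$ is the circular $\beta$-ensemble, and $b\equiv2$, $N=\infty$ is the bulk of the GUE.

Fix an even smooth function $\theta$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. With $p$ running over $(2\pi/N)\Z$, set
\begin{equation}
\lambda(p)=2\sum_{n\ge1}W''(n)(1-\cos pn),\qquad
\cC(y)=\frac1N\sum_{p\ne0}\frac{\theta(p)\cos py}{\lambda(p)},\qquad
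D(y)=e^{-4\pi^2[\cC(0)-\cC(y)]}.
\label{D}
\end{equation}
Thus $\lambda$ is the spectrum of the Hessian of $H$ at equal spacing, and $D$ is the corresponding Debye--Waller factor. For $N=\infty$ the sum in $\cC(0)-\cC(y)$ becomes an integral.

Consider points $y_1,\dots,y_m$ whose mutual distances on the circle lie between $R$ and $C_0R$, with $m$ and $C_0$ fixed. Put $\delta=1/100$ and
\[
w=R^{1-\delta},\qquad \zeta(t)=\theta(16t/R),\qquad \chi_w(t)=\int\frac{dp}{2\pi}\,\theta(wp)e^{ipt}.
\]
For $l\in\Z^m$, the $l$-th harmonic is the local Fourier coefficient
\begin{equation}
A_l(y)=\int d^mt\;\rho_m(y+t)\prod_{a=1}^m\zeta(t_a)\chi_w(t_a)\,e^{-2\pi il_a(y_a+t_a)} .
\label{Al}
\end{equation}

\medskip\noindent\textbf{Theorem.} {\it Assume (\ref{hyp}). At points with mutual distances at least $2$, $\rho_m$ has a limit as $N\to\infty$. There are real constants $a_l=a_{-l}$, with $a_0=1$, such that the following holds as $R\to\infty$, uniformly in $2R\le N\le\infty$.

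(a) For all $\eps,M>0$,
\begin{equation}
\rho_m(y)=\sum_{|l|\le R^\eps,\ \sum_al_a=0}e^{2\pi il\cdot y}A_l(y)+O(R^{-M}).
\label{thA}
\end{equation}
If $b$ is bounded, finitely many $l$ suffice for each $M$.

(b) For each $l$ with $\sum_al_a=0$ there is $\alpha>0$ such that
\begin{equation}
A_l(y)=\Big[\prod_aa_{l_a}+O(R^{-\alpha})\Big]\prod_{a<a'}D(y_a-y_{a'})^{-l_al_{a'}} .
\label{thB}
\end{equation}

(c) For $m=2$ and some $\alpha>0$,
\begin{equation}
A_0=1-\frac1{4\pi^2}(\ln D)''(y_1-y_2)+O(R^{-2-\alpha}).
\label{thC}
\end{equation}
The error terms depend on $W$ only through the constants in (\ref{hyp}).}
\medskip

For bounded $b$ one has $D(y)=O(y^{-c})$ with $c>0$, and the theorem gives
\begin{equation}
\rho_2(0,y)=1-\frac{(\ln D)''(y)}{4\pi^2}+2a_1^2D(y)\cos2\pi y+O\big(y^{-2-\alpha}+y^{-\alpha}D(y)\big).
\label{pair}
\end{equation}
This is the Andreev--Altshuler formula, with $D$ in place of the spectral determinant. It holds even when $D$ is not a power law.

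Section \ref{s2} treats the one-point function, which sets up the technique and defines the amplitudes $a_l$. Section \ref{s3} proves the theorem. Section \ref{s4} recovers the GUE, gives conditions under which the amplitudes do not vanish, and works out examples, including a sharp criterion for crystalline order. Section \ref{s5} lists what remains open. Three estimates are proved in the appendices.

\section{One-Point Function}
\label{s2}

We write $X\prec\varrho$, or $X=O_\prec(\varrho)$, if $\|X\|_P\le C_{P,\eps}N^\eps\varrho$ for every moment $P<\infty$ and every $\eps>0$. A quantity is {\it negligible} if it is $O(N^{-M})$ for every $M$. A {\it scale} is a number between $N^{\delta'}$ and $N$, for some fixed $\delta'>0$. On the circle, $|x|$ denotes the distance to $N\Z$.

From (\ref{hyp}) we have $|W_N^{(k)}(x)|\prec|x|^{-k}$ for $k\ge1$. For $0<|p|\le2$,
\begin{equation}
\lambda(p)\ge c|p|,\qquad |\partial_p^k\lambda(p)^{-1}|\le C_{k,\eps}|p|^{-1-k-\eps}.
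\label{symb}
\end{equation}
The first bound follows by comparison with $b\equiv c_0$. For the second, split the sum in (\ref{D}) into smooth dyadic blocks and sum by parts in those with $n>1/|p|$. We shall often use Poisson summation in the following form: a function of $p$ which is smooth on the scale $1/L$ has a negligible Fourier sum at distances beyond $LN^\eps$.

Lift the levels to the line and order them, with $x_j=j+u_j$ and $u_{j+N}=u_j$. Their mean displacement $\bar u$ does not enter $H$. We take it to be an independent centered Gaussian variable of variance $\sigma^2=(\ln N)^2$. Then $\bar u$ is uniform modulo $1$ up to a negligible relative error, so the unlabelled levels keep their law to that accuracy. Appendix \ref{app1} shows that convexity implies
\begin{equation}
\|u_j-\bar u\|_P\le CP^2c_0^{-1/2}\ln N,\qquad\text{hence}\qquad\max_j|u_j|\prec1 .
\label{rig}
\end{equation}

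On the circle the mean density is flat. The counterpart of the oscillating density of states of Ref.~\cite{KM} is the density seen from the center of mass, whose harmonics are $\E e^{ik(u_0-\bar u)}$ with $k\in2\pi\Z$. We therefore study averages of $e^{iq\cdot u}$, for real vectors $q$ indexed by $\Z/N\Z$.

For a smooth periodic function $\psi$ put $\nabla_\psi=\sum_j\psi(x_j)\partial_j$. The weight vanishes when two levels meet, so integration by parts gives the loop equation
\begin{equation}
\E[\nabla_\psi X]=\E[T_\psi X],\qquad T_\psi=\nabla_\psi\Big(H+\frac{\bar u^2}{2\sigma^2}\Big)-\sum_j\psi'(x_j).
\label{loop}
\end{equation}
Call $\psi$ an {\it $r$-field} if $|\psi|\prec1$ and, for some point $z$, $|\psi^{(k)}(x)|\prec(r+|x-z|)^{-k}$ for all $k\ge1$. Fix $\kappa=1/9$. Let $\cO_r(\varrho)$ be the class of observables $Y$ such that
\[
\nabla_{\psi_1}\cdots\nabla_{\psi_k}Y\prec\varrho\,r^{-\kappa k}\qquad\text{for all $k\ge0$ and all $r$-fields }\psi_1,\dots,\psi_k .
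\]
The product of members of $\cO_r(\varrho)$ and $\cO_r(\varrho')$ lies in $\cO_r(\varrho\varrho')$. Note also that an $r$-field is an $r'$-field for every $r'\le r$.

Let $\cA$ be the convolution on $\Z/N\Z$ with eigenvalues $\lambda(p)$, where we now set $\lambda(0)=1/(N\sigma^2)$. Appendix \ref{app2} proves that, for scales $r'\le r$ and any $r$-field $\psi$,
\begin{equation}
T_\psi=u\cdot\cA\psi+\cE_\psi,\qquad \cE_\psi\in\cO_{r'}(r^{-\kappa}).
\label{Tdec}
\end{equation}

We use this to integrate out the modes with $|p|\lesssim1/r$. Let $|q|_1\le r^{\kappa/4}$. Define $q^<$ by multiplying the Fourier transform $\hat q(p)$ by $\theta(rp)$, and put $q^>=q-q^<$. The equation $\cA\psi=q^<$ is solved by
\[
\psi(x)=\sum_jq_jG_r(x-j),\qquad G_r(x)=\frac1N\sum_p\frac{\theta(rp)}{\lambda(p)}e^{ipx}.
\]
By (\ref{symb}) and a dyadic decomposition in $p$, $G_r$ is an $r$-field.

For $0\le t\le1$ put $q_t=q-tq^<$ and $\Phi_t(Y)=\E[Ye^{iq_t\cdot u}]$. Differentiation in $t$ brings down $-iq^<\cdot u=-i(T_\psi-\cE_\psi)$. The loop equation then gives the exact identity
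\begin{equation}
\frac{d}{dt}\Phi_t(Y)=(q_t\cdot\psi)\,\Phi_t(Y)+\Phi_t(K_tY),\qquad
K_tY=-i\nabla_\psi Y+Y\Big[i\cE_\psi+\sum_jq_{t,j}\big(\psi(x_j)-\psi(j)\big)\Big].
\label{flow}
\end{equation}
By (\ref{rig}) and (\ref{Tdec}), the square bracket lies in $\cO_{r'}((1+|q|_1^2)r^{-\kappa})$ for every scale $r'\le r$. Hence $K_t$ maps $\cO_r(\varrho)$ into $\cO_r(\varrho r^{-\kappa/2})$.

The coefficient $q_t\cdot\psi=N^{-1}\sum_p|\hat q(p)|^2\theta(rp)[1-t\theta(rp)]/\lambda(p)$ is nonnegative. The integrating factor $\exp(-\int_0^tq_{t'}\cdot\psi\,dt')$ is therefore at most $1$. At $t=1$ it equals
\[
\gamma_r(q)=\exp\Big\{-\frac1{2N}\sum_p\frac{\Theta(rp)|\hat q(p)|^2}{\lambda(p)}\Big\},\qquad\Theta=1-(1-\theta)^2 .
\]
Integrating (\ref{flow}) and iterating $n_0$ times, we obtain for $Y\in\cO_r(\varrho)$
\begin{equation}
\E[Ye^{iq\cdot u}]=\gamma_r(q)\,\E[(Y+Y')e^{iq^>\cdot u}]+O_\prec(\varrho r^{-\kappa n_0/2}),\qquad
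Y'=\sum_{n=1}^{n_0}(-1)^n\!\!\int\limits_{0<t_1<\dots<t_n<1}\!\!K_{t_n}\cdots K_{t_1}Y\,d^nt .
\label{iter}
\end{equation}
Since $n_0$ is arbitrary, the first consequence is an upper bound: for every $M$,
\begin{equation}
|\E[Ye^{iq\cdot u}]|\prec\varrho\,[\gamma_r(q)+N^{-M}].
\label{upper}
\end{equation}

An absolute bound on $Y'$ would not give an asymptotic formula, because the main term $\E e^{iq^>\cdot u}$ can be much smaller than $Y'$. We therefore apply (\ref{upper}) to the correction itself, at a smaller scale $r'\le r/2$. Take $Y=1$ and $|q|_1=O(1)$. Each term of $Y'$ contains the bracket of (\ref{flow}) or one of its derivatives, so $Y'\in\cO_{r'}(r^{-\kappa})$. Also $\gamma_r(q)\gamma_{r'}(q^>)=\gamma_{r'}(q)$, since $\theta(r'p)=1$ on the support of $\theta(rp)$. Thus
\begin{equation}
\E e^{iq\cdot u}=\gamma_r(q)\,\E e^{iq^>\cdot u}+O_\prec\big(r^{-\kappa}\gamma_{r'}(q)+N^{-M}\big).
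\label{reduce}
\end{equation}
The point of (\ref{reduce}) is that the gain $r^{-\kappa}$ stays fixed while $r'$ can be taken to be an arbitrarily small power of $N$.

Now let $k$ be fixed and real, and take $q_j=k(\delta_{j0}-1/N)$. For $r\le N^{1/2}$, Poisson summation gives, up to a negligible relative error,
\[
\gamma_r(q)=e^{-k^2\cC(0)/2}\,e^{k^2v_r/2},\qquad v_r=\int\frac{dp}{2\pi}\,\frac{\theta(p)-\Theta(rp)}{\lambda(p)} .
\]
The number $v_r$ does not depend on $N$. By (\ref{symb}), $0\le v_r\le C\ln r$ and $\cC(0)\le C\ln N$. Further, $e^{iq^>\cdot u}=U_0(k)$, where
\[
U_j(k)=\exp\Big\{ik\sum_{n\in\Z}\chi_r(n)(u_j-u_{j+n})\Big\}.
\]
This depends only on the gaps $g_i=x_{i+1}-x_i$. The coefficient of $g_i$ in the exponent does not depend on $N$ and decays faster than any power of $1+|i-j|/r$. Choosing $r'$ small enough in (\ref{reduce}), we get
\begin{equation}
a_N(k):=e^{k^2\cC(0)/2}\,\E e^{ik(u_0-\bar u)}=e^{k^2v_r/2}\,\E U_0(k)+O(r^{-\kappa/2}).
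\label{aN}
\end{equation}

It remains to compare different sizes. Appendix \ref{app1} shows the following. If $O$ is a function of at most $N^{1/8}$ consecutive gaps, with partial derivatives bounded by $1$, then
\begin{equation}
|\E_NO-\E_{N'}O|\le CN^{-1/4}\qquad\text{for }N\le N'\le2N .
\label{compare}
\end{equation}
Up to a negligible error, $U_0(k)$ depends on $3r^2$ gaps. For $r\le N^{1/20}$ we conclude that $|a_N(k)-a_{N'}(k)|\le C(r^{Ck^2}N^{-1/4}+r^{-\kappa/2})$. Take $r$ to be a small power of $N$ and sum over successive doublings of $N$. Then $a_N(k)$ converges to a limit $a(k)$, and for some $\alpha>0$
\begin{equation}
\E e^{ik(u_0-\bar u)}=[a(k)+O(N^{-\alpha})]\,e^{-k^2\cC(0)/2}.
\label{onept}
\end{equation}
Reflection symmetry makes $a(k)$ real and even, and $a(0)=1$. The amplitudes in the theorem are $a_l=a(2\pi l)$.

\section{Correlation Functions}
\label{s3}

We first assume $N\le R^\Lambda$, with $\Lambda$ large but fixed, so that $R$ is a scale. This restriction is removed at the end of the section. Introduce
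\[
Z_a=\sum_{j\in\Z}\zeta(x_j-y_a)e^{-i\omega_ax_j},\qquad\cZ(\omega)=\E\prod_{a=1}^mZ_a ,
\]
where the average is taken in the original unlabelled ensemble. The windows are disjoint, so $\cZ$ is the Fourier transform of $\rho_m(x)\prod_a\zeta(x_a-y_a)$.

Two estimates confine $\cZ$ to a neighborhood of the lattice $2\pi\Z^m$. The first is
\begin{equation}
|\cZ(\omega)|\prec R^m(1+|\omega|)^{-M}\qquad\text{for every }M .
\label{high}
\end{equation}
To prove it, pick $a$ with $|\omega_a|$ largest and use the $R$-field $\psi(x)=\theta(8(x-y_a)/R)$. It equals $1$ on the $a$-th window and $0$ on the others. The loop equation holds in the unlabelled ensemble with the $\bar u$ term omitted. Writing $Z_a[\zeta]$ to display the window, it reads
\[
i\omega_a\,\E\big[Z_a[\zeta]X\big]=\E\big[Z_a[\zeta']X\big]+\E\big[Z_a[\zeta](\nabla_\psi X-T_\psi X)\big].
\]
Start from $X=\prod_{a'\ne a}Z_{a'}$ and iterate $M$ times. By (\ref{rig}) each $Z_a\prec R$, and Appendix \ref{app2} gives $\nabla_\psi^kT_\psi\prec1$. This proves (\ref{high}). The argument needs only that the mutual distances be at least $R\ge1$.

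The second estimate is proved in Appendix \ref{app3}:
\begin{equation}
\cZ(\omega)\ \text{is negligible if }|\omega|\le N\text{ and }\mathrm{dist}(\omega_a,2\pi\Z)\ge1/w\text{ for some }a .
\label{off}
\end{equation}
We may therefore insert $\prod_a\sum_{l_a}\theta(w(\omega_a-2\pi l_a))$ into the Fourier inversion formula for $\rho_m(y)$ at negligible cost. This gives $\rho_m=\sum_le^{2\pi il\cdot y}A_l$, with $A_l$ as in (\ref{Al}). By (\ref{high}), the terms with $|l|>R^\eps$ are negligible.

Since $w\ll R$, the window $\zeta$ can now be dropped from (\ref{Al}). In the labelled ensemble, up to negligible terms,
\begin{equation}
A_l=\sum_{j_1,\dots,j_m}\E\big[Y_j\,e^{iq\cdot u}\big],\qquad Y_j=\prod_a\chi_w(x_{j_a}-y_a),\qquad q=\sum_ak_a\delta_{j_a},\qquad k_a=-2\pi l_a .
\label{labels}
\end{equation}
Only labels with $|j_a-y_a|\le wN^\eps$ matter. For every scale $r\le w$, direct differentiation shows that
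\begin{equation}
Y_j\in\cO_r(w^{-m}),\qquad Y_j-\prod_a\chi_w(j_a-y_a)\in\cO_r(w^{-m-1/2}).
\label{Yj}
\end{equation}

Apply (\ref{upper}) with $r=R^{1/2}$; it covers all $|l|\le R^\eps$ if $\eps$ is small. If $\sum_al_a\ne0$, the mode $p=0$ alone gives $\gamma_r(q)\le e^{-2\pi^2\sigma^2}$, which is negligible. If $b$ is bounded, then $\lambda(p)\le C|p|$. Keep in the exponent of $\gamma_r$ only a smoothly cut range $R^{-3/4}\lesssim|p|\lesssim R^{-1/2}$. In this range the cross terms between different $j_a$ are negligible, and the diagonal terms give $\gamma_r(q)\le R^{-c|l|^2}$. This proves (a).

Next fix $l$ with $\sum_al_a=0$, and let $r'\ll r\le R^{1/2}$ be scales. Denote by $\cG(y)=\prod_{a<a'}D(y_a-y_{a'})^{-l_al_{a'}}$ the product in (\ref{thB}). The kernel of $[\theta(p)-\Theta(rp)]/\lambda(p)$ equals $v_r$ at the origin and is negligible at distances of order $R$. Hence, up to a negligible relative error,
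\[
\gamma_r(q)=\cG(j)\prod_ae^{k_a^2v_r/2}.
\]
By (\ref{symb}) we have $|\cC'(x)|\prec1/R$ for $|x|\ge R/2$, so $\cG(j)/\cG(y)=1+O_\prec(w/R)$. We also have $|\ln D(x)|\le C\ln R$ for $|x|\le2C_0R$. Thus $\cG\ge R^{-C}$, and negligible terms remain negligible after division by $\cG$.

In (\ref{labels}), replace $Y_j$ by its value at $u=0$, using (\ref{Yj}) and (\ref{upper}). Then apply (\ref{reduce}). The result is
\begin{equation}
\frac{A_l(y)}{\cG(y)}=\E\prod_a\Big[e^{k_a^2v_r/2}\sum_j\chi_w(j-y_a)U_j(k_a)\Big]
+O_\prec\Big(r^C\big(w/R+w^{-1/2}\big)+r^{-\kappa}r'^{\,C}\Big),
\label{fact}
\end{equation}
where $C$ depends on $l$ but not on the choice of $r$ and $r'$.

Each sum over $j$ has mean $\E U_0(k_a)$, because $\sum_j\chi_w(j-y)=1$. Its gradient with respect to the gaps has Euclidean norm $O(rw^{-1/2})$. By the concentration inequality (\ref{BL}) of Appendix \ref{app1}, it differs from its mean by $O_\prec(rw^{-1/2})$. So the average in (\ref{fact}) factorizes, and by (\ref{aN}) and (\ref{onept}) each factor is $a_{l_a}$ up to a negative power of $R$. Choose $r$ to be a small power of $R$, and then $r'$ to be a small power of $r$. This proves (b).

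The smooth part of the two-point function needs more precision. Put $f_a(j)=w\chi_w'(j-y_a)$, periodized, so that $|f_a|_1=O(1)$. Taylor expansion gives
\[
\sum_j\chi_w(x_j-y_a)=1+w^{-1}f_a\cdot u+O_\prec(w^{-2}).
\]
The left side has mean $1$, so $A_0-1=w^{-2}\E[(f_1\cdot u)(f_2\cdot u)]+O_\prec(w^{-3})$. The function $\psi=\sum_jf_1(j)G_{w/2}(\cdot-j)$ solves $\cA\psi=f_1$. Equations (\ref{loop}) and (\ref{Tdec}) with $X=f_2\cdot u$ show that the last average is $f_2\cdot\psi+O_\prec(w^{-\kappa})$. Therefore
\[
A_0=1+\frac1N\sum_{p\ne0}\frac{p^2\theta(wp)^2}{\lambda(p)}\cos p(y_1-y_2)+O_\prec(w^{-2-\kappa}).
\]
Replacing $\theta(wp)^2$ by $\theta(p)$ makes a negligible change, and turns the sum into $-\cC''=-(\ln D)''/4\pi^2$. Since $(1-\delta)(2+\kappa)>2$, this proves (c).

We now let $N$ be arbitrarily large compared with $R$. The bound (\ref{high}), with windows of unit size, shows that the gradient of $\rho_m$ is $O_\prec(1)$ wherever the mutual distances are at least $1$. Suppose they lie between $2$ and $N^{\eps_0}$, and put $y_m=0$. Averaging $\rho_m$ over the other variables with a smooth bump $F$ of width $N^{-\eps_0}$ changes it by $O_\prec(N^{-\eps_0})$. The averaged function is
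\[
\E\sum_{j_1,\dots,j_{m-1}}F(x_{j_1}-x_0-y_1,\dots,x_{j_{m-1}}-x_0-y_{m-1}).
\]
By (\ref{rig}) we may restrict the labels to $|j_a|\le2N^{\eps_0}$. The sum is then a function of $O(N^{\eps_0})$ gaps, with derivatives at most $N^{C\eps_0}$. For $\eps_0$ small, (\ref{compare}) and successive doublings give
\begin{equation}
|\rho_m^{(N)}(y)-\rho_m^{(N')}(y)|\le CN^{-\alpha_0}\qquad\text{for all }N'\ge N ,
\label{limit}
\end{equation}
with $\alpha_0>0$ depending only on $m$. In particular the limit exists.

For $N>N_0=\lfloor R^\Lambda\rfloor$, including $N=\infty$, both $\rho_m$ and $A_l$ thus differ from their values at $N_0$ by $O(N_0^{-\alpha_0})$. The Riemann sums $\ln D$ and $(\ln D)''$ differ from their values at $N_0$ by $O(R^2/N_0)$. Taking $\Lambda$ large, depending on $M$ or on $l$, extends (a), (b) and (c) to all $N$. The theorem is proved.

\section{Discussion of the method}
\label{s4}

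We begin with the solvable case $b\equiv\beta$, where $\lambda(p)=\beta\pi|p|(1-|p|/2\pi)$ and
\[
\cC(y)=-\frac{1}{\beta\pi^2}\ln|2\sin(\pi y/N)|+O(1/|y|).
\]
Morris's integral \cite{FW} states that the integral of $\prod_je^{i\vartheta_j(s-s')/2}|1+e^{i\vartheta_j}|^{s+s'}\prod_{j<k}|e^{i\vartheta_j}-e^{i\vartheta_k}|^\beta$ over $[-\pi,\pi]^n$ depends on $s$ and $s'$ through the factor
\[
\prod_{j=0}^{n-1}\frac{\Gamma(1+s+s'+j\beta/2)}{\Gamma(1+s+j\beta/2)\,\Gamma(1+s'+j\beta/2)} .
\]
Fix the level $x_0$ and take $n=N-1$, $s=\beta/2+l$, $s'=\beta/2-l$. For $l\ge1$ this gives
\[
\E e^{2\pi il(u_0-\bar u)}=\prod_{j=1}^{N-1}\prod_{i=1}^l\frac{j\beta/2+1-i}{j\beta/2+i}=N^{-2l^2/\beta}[d_l+o(1)],\qquad
d_l=\prod_{i=1}^l\frac{\Gamma(1+2i/\beta)}{\Gamma(1-2(i-1)/\beta)} .
\]
The $l$-th harmonic of $\rho_2$ at $N=\infty$ is then $2d_l^2(2\pi y)^{-4l^2/\beta}\cos2\pi ly$ to leading order. This agrees with the replica result \cite{GK} and, for $l=1$, with Ref.~\cite{Ass}; we include it as a check. At $\beta=2$ one has $d_1=1$ and $d_l=0$ for $l\ge2$, and (\ref{pair}) becomes $1-(1-\cos2\pi y)/(2\pi^2y^2)$. Its two terms are those of the symmetric saddle point and of the saddle point with one broken replica in each sector in Ref.~\cite{KM}. Our $l$ plays the role of the number of broken replicas, although for a general $W$ we have no replica integral.

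When an amplitude vanishes, (\ref{thB}) is only an upper bound. Two observations show that this does not happen in large families.

First, $a_l$ is determined by finite distances. Suppose that a sequence of potentials obeys (\ref{hyp}) with common constants, and that $b$ converges pointwise to the index of a potential $W$ of the same class. At fixed $N$, $a_N(k)$ converges by dominated convergence. The error in (\ref{onept}) is uniform, so $a_l$ converges as well. Since $d_1\ne0$, it follows that $a_1\ne0$ whenever $b$ is close enough to a constant $\beta$ on a long enough interval $[1/L,L]$. Outside that interval $b$ is restricted only by (\ref{hyp}), with fixed constants.

Second, for every $W$ and $l$, the amplitude $a_l$ of the potential $\tau W$ tends to $1$ as $\tau\to\infty$. Indeed, the proof of (\ref{onept}) uses the upper bounds in (\ref{hyp}) only up to factors $N^\eps$, so it is uniform for $1\le\tau\le(\ln N)^3$. Take $N=\lceil\exp\tau^{1/3}\rceil$. Then $\|u_0-\bar u\|_2=O(\tau^{-1/6})$ by (\ref{rig}), and $\cC(0)=O(\tau^{-2/3})$. Hence $a_N(k)\to1$, and so does $a(k)$.

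We turn to examples at $N=\infty$; by the second observation, each can be realized with $a_1\ne0$. Comparing the sum in (\ref{D}) with an integral gives
\[
\lambda(p)=2|p|\int_0^\infty b(t/|p|)\,\frac{1-\cos t}{t^2}\,dt+O(|p|^{2-\eps}).
\]
For slowly varying $b$ this yields $\lambda(p)\sim\pi|p|\,b(1/|p|)$ and $-\ln D(y)\sim4\int^ydx/(xb(x))$ when the last integral diverges. The explicit integrals give the following behavior of the oscillation.
\begin{itemize}
\item If $b(x)=\beta+c/\ln x$ for large $x$, then $D(y)\asymp y^{-4/\beta}(\ln y)^{4c/\beta^2}$.
\item If $b(x)=\beta(2+\sin\ln\ln x)$ for large $x$, then $\ln D(y)/\ln y$ has no limit. There is no decay exponent.
\item If $b$ crosses over smoothly from $\beta_1$ to $\beta_2$ between $L$ and $2L$, then $D(y)\asymp L^{-4/\beta_1}(y/L)^{-4/\beta_2}$ for $y\ge L$. The theorem holds uniformly in $L$ and describes the whole crossover.
\item If $b(x)=\beta(\ln x)^\gamma$ for large $x$, then $-\ln D(y)\sim4(\ln y)^{1-\gamma}/(\beta(1-\gamma))$ for $0<\gamma<1$. For $\gamma=1$ one finds $D(y)\asymp(\ln y)^{-4/\beta}$, and for $\gamma>1$ $D$ has a positive limit.
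\end{itemize}
The last example illustrates a general criterion. By the Riemann--Lebesgue lemma, $D(y)$ has a positive limit if
\begin{equation}
\int_0^1\frac{dp}{\lambda(p)}<\infty ,
\label{crystal}
\end{equation}
and tends to zero otherwise. If (\ref{crystal}) fails, each nonzero harmonic of $\rho_2$ vanishes at infinity. If it holds and $a_1\ne0$, the first harmonic has a positive limit, and the levels have crystalline long range order. In particular, (\ref{crystal}) is necessary and sufficient for such order at low temperature.

The ingredients of the proof have a history. Loop equations for log-gases go back to Johansson \cite{Joh}. Convexity was used for single gaps by Erd\H{o}s and Yau \cite{EY}, and for characteristic functions of gradient fields by Conlon and Spencer \cite{CS}. The closest in technique are Boursier's works on the Riesz gas \cite{Bour}. They combine the Brascamp--Lieb inequality, transport and Combes--Thomas estimates to obtain a central limit theorem, the decay of gap correlations and the thermodynamic limit. Reading amplitudes off finite size one-point averages, as in (\ref{onept}), is a known idea for Luttinger liquids \cite{SGCI}. Two steps are specific to the present problem. The two-scale reduction (\ref{reduce}) controls a term of arbitrarily small polynomial size to relative accuracy. The screening transformation of Appendix \ref{app3} separates the harmonics to all orders.

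\section{Conclusion and perspectives}
\label{s5}

The structure which Kamenev and M\'ezard found in the GUE does not require integrability, nor even a Dyson index. For all repulsions obeying (\ref{hyp}), the correlation functions split into harmonics, and each harmonic is fixed by the phonon spectrum $\lambda(p)$ up to one constant for each point.

Several questions remain. We have not justified the replica continuation itself, since the proof does not use it. The exponent $\alpha$ is not optimal and depends on $l$. We do not know whether $a_1$ can vanish for a convex repulsion. Convexity is used in all three appendices, and we have no result without it. Finally, if $b(x)\to0$, as in plasma models of a metal beyond the Thouless energy, the oscillations should decay faster than any power. Reaching them would require control of the remainder in (\ref{iter}) as $n_0$ grows with $N$.

\appendix

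\section{}
\label{app1}

This appendix proves the concentration estimates and (\ref{compare}). The gaps have a log-concave law on a simplex, invariant under cyclic shifts, so $\E(x_j-x_i)=j-i$. A positive log-concave variable $X$ satisfies $\|X\|_P\le CP\,\E X$ and $\mathrm{Prob}(X\le t\,\E X)\le Ct$ \cite{BGVV}. In particular $\|x_j-x_i\|_P\le CP(j-i)$.

Let sums over pairs run here over $1\le i\le N$ and $i<j<i+N$. The Hessian of $H$, evaluated on a vector $\xi$, is at least $\frac{c_0}2\sum(\xi_j-\xi_i)^2/(x_j-x_i)^2$. The Brascamp--Lieb inequality \cite{BLieb} states that $\mathrm{Var}\,F\le\E[\nabla F\cdot(\nabla^2H)^{-1}\nabla F]$. Apply it to the signed power $P/2$ of $F$ minus its median, and use H\"older's inequality. If $dF=\sum J_{ij}\,d(x_j-x_i)$, the result is, for $P\ge2$,
\begin{equation}
\|F-\E F\|_P\le CPc_0^{-1/2}\Big\|\Big(\sum J_{ij}^2(x_j-x_i)^2\Big)^{1/2}\Big\|_P .
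\label{BL}
\end{equation}

Let $I\subset I'$ be intervals of labels with $|I'|\le2|I|$. The averages of $u$ over $I$ and $I'$ differ by $(|I||I'|)^{-1}\sum_{i\in I,\,j\in I'\setminus I}(u_i-u_j)$. This has mean zero, and by (\ref{BL}) its norm is at most $CP^2c_0^{-1/2}$. A chain of $O(\ln N)$ such intervals leads from a single label to the whole circle, which proves (\ref{rig}).

For (\ref{compare}) we may take $O$ real. In both systems consider the levels $0,\dots,n$, with $n=\lfloor N/2\rfloor$. Write $x_j-x_0=Sz_j$ with $z_n=n$. Let $\mathcal B$ denote the data consisting of $S$ and the gaps outside this block. Given $\mathcal B$, the vector $z$ has density proportional to $e^{-H}$.

Average $O$ over its translates inside the block. The derivatives of this average are $O(N^{-7/8})$, so by (\ref{BL}) it differs from $\E O$ by at most $CP^2N^{-3/8}$ in $L^P$. Optimizing in $P$, the difference exceeds $N^{-1/4}$ with probability at most $C\exp(-cN^{1/16})$. Let $F(z)$ be the same average evaluated on the gaps of $z$. It differs from the previous one by $O(|S-1|N^{1/8})$.

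Call $\mathcal B$ good if $|u_j-u_0|\le N^\eps$ for all labels $j$ outside $\{1,\dots,n-1\}$ and all its gaps exceed $N^{-3}$. Then $|S-1|\le CN^{\eps-1}$. Call $z$ good if $|z_j-j|\le N^\eps$ for all $j$ and its gaps exceed $N^{-3}$. Both events have probability $1-o(1)$. By Markov's inequality there is a good $\mathcal B$ for which
\[
\mathrm{Prob}(z\text{ good}\,|\,\mathcal B)\ge3/4,\qquad
\mathrm{Prob}\big(|F-\E_NO|>2N^{-1/4}\,\big|\,\mathcal B\big)\le\exp(-N^{1/20}).
\]
Choose $\mathcal B'$ in the same way for the size $N'$.

The forces cancel at equal spacing. Up to a constant, $H$ is therefore the sum over unordered pairs of
\[
W_N(x_j-x_i)-W_N(j-i)-W_N'(j-i)(u_j-u_i).
\]
On good data this is at most $N^{C\eps}/|i-j|^2$ in modulus. The pairs with exactly one label in $\{1,\dots,n-1\}$ thus contribute $O(N^{C\eps})$ in total. For pairs with both labels there, replacing $W_N$ by $W$ costs $N^{C\eps-2}$ per pair, since $W_N''-W''\prec N^{-2}$ on $(0,2N/3)$. Replacing $S$ by $1$ costs $N^{C\eps}|S-1|/|i-j|$ per pair. Both errors also sum to $O(N^{C\eps})$. Hence, on the set of good $z$, the ratio of the two conditional densities varies by a factor of at most $\exp(N^{C\eps})$.

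Let $\Omega$ be the set of good $z$ with $|F-\E_NO|\le2N^{-1/4}$, and define $\Omega'$ likewise for $N'$. If the two sets were disjoint, we would have
\[
\tfrac14\le\mathrm{Prob}(\Omega|\mathcal B)\,\mathrm{Prob}(\Omega'|\mathcal B')
\le e^{N^{C\eps}}\mathrm{Prob}(\Omega'|\mathcal B)\,\mathrm{Prob}(\Omega|\mathcal B')\le\exp(N^{C\eps}-N^{1/20}).
\]
This is false for small $\eps$ and large $N$. So the sets intersect, and (\ref{compare}) follows.

\section{}
\label{app2}

Here we prove (\ref{Tdec}). With $\cK(x,x')=W_N'(x-x')[\psi(x)-\psi(x')]$,
\[
T_\psi=\sum_{\rm pairs}\cK(x_i,x_j)-\sum_j\psi'(x_j)+\frac{\bar u}{N\sigma^2}\sum_j\psi(x_j).
\]
At $u=0$, the sum of $\cK$ over pairs at a given label distance vanishes by telescoping. Since $W_N'$ is odd, the part of $\sum\cK$ linear in $u$ is $\sum_{i\ne j}u_iW_N''(i-j)[\psi(i)-\psi(j)]$. Together with $\bar u(N\sigma^2)^{-1}\sum_j\psi(j)$, this is $u\cdot\cA\psi$.

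Put $\ell=r^{1/3}$, and call a pair short if its label distance is at most $\ell$. We show that each piece $X$ of the remainder $\cE_\psi$ satisfies
\begin{equation}
\nabla_{\psi_1}\cdots\nabla_{\psi_k}X\prec r^{-1/3}\,r'^{\,-(k-2)_+/3}
\label{piece}
\end{equation}
for all $k\ge0$ and all $r'$-fields $\psi_i$. This implies (\ref{Tdec}) with $\kappa=1/9$. All these quantities have moments bounded by powers of $N$, as the divided difference form below shows. We may therefore work on the event $\max|u_j|\le N^\eps$. There $\sum_j|\psi^{(n)}(x_j)|\prec r^{1-n}$ for $n\ge1$.

{\it Long pairs.} At distance $t>\ell$, a derivative of $\cK$ of order $n\ge1$ is bounded by terms $t^{-1-n}|\psi(x)-\psi(x')|$, and by terms $t^{-1-n+n'}|\psi^{(n')}|$ with $1\le n'\le n$. The sum of $|\psi(x)-\psi(x')|$ over pairs at distance $t$ is $O_\prec(t)$. Summing over $t$, we find that the derivatives of order $n$ add up to $O_\prec(\ell^{1-n})$.

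Now consider the remainder of the first order Taylor expansion of $\cK(x_i,x_j)$ in $u_i$ and $u_j$. Its derivatives of order $n\ge0$, summed over long pairs, are $O_\prec(\ell^{-1-(n-2)_+})$. Each $\nabla_{\psi_i}$ either differentiates this remainder or differentiates one of the fields, and the latter gains $1/r'$. Since $\min(\ell,r')\ge r'^{\,1/3}$, (\ref{piece}) follows.

{\it Short pairs.} Write $\cK=\Omega(t)\,\psi[x,x']$, where $t=x'-x$, $\Omega(t)=tW_N'(t)$, and $\psi[x,x']$ is the mean of $\psi'$ over the segment. We may cut $\Omega$ off smoothly beyond $N/4$, and then $(t\partial_t)^n\Omega\prec1$. Replacing $\psi[x_i,x_{i+n}]$ by $\psi'(i)$ changes the sum over short pairs by $O_\prec(\ell^2/r)$. What is left is
\[
\sum_i\psi'(i)\sum_{1\le n\le\ell}\Omega(x_{i+n}-x_i).
\]
By cyclic invariance its mean is $O_\prec(\ell)\sum_i\psi'(i)=O_\prec(\ell/r)$. By (\ref{BL}) its fluctuation is $O_\prec([\ell\sum_i\psi'(i)^2]^{1/2})=O_\prec((\ell/r)^{1/2})$. This proves (\ref{piece}) for $k=0$.

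For $k\ge1$ use $\nabla_{\psi_i}t=t\,\psi_i[x,x']$. Every term is then a factor $(t\partial_t)^n\Omega$ times averages over the segment of $\psi,\psi_1,\dots,\psi_k$ and their derivatives. The total order of differentiation is $k+1$, and $\psi$ carries at least one derivative. If it carries all of them, the sum over short pairs is $O_\prec(\ell r^{-k})$. Otherwise, bound the derivative of $\psi$ by its supremum, and sum a differentiated $\psi_i$ over the position of the pair. This gives $O_\prec(\ell^2r^{-1}r'^{\,1-k})$, which suffices.

{\it Other pieces.} The linear term of the short pairs has to be subtracted. It is
\[
\sum_iu_i\sum_{1\le n\le\ell}W_N''(n)[2\psi(i)-\psi(i+n)-\psi(i-n)].
\]
Its coefficients have total modulus $O_\prec(\ell/r)$, and $k\ge1$ derivatives of $u_i$ are $O_\prec(r'^{\,1-k})$. The Jacobian term $\sum_j\psi'(x_j)$ is $O_\prec(1/r)$ because $\int\psi'=0$, and its derivatives are estimated as for short pairs. The last piece is $\bar u(N\sigma^2)^{-1}\sum_j[\psi(x_j)-\psi(j)]$, whose $k$-th derivatives are $O_\prec(N^{-1}r'^{\,-(k-2)_+})$. All three obey (\ref{piece}).

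Section \ref{s3} also uses $\nabla_\psi^kT_\psi\prec1$, without the $\bar u$ term, for any $r\ge1$. To see this take $\ell=N^{\eps'}$, with $\eps'>0$ arbitrary. The short pairs and the Jacobian are $O_\prec(\ell^2)$, together with their derivatives. The sum over long pairs vanishes at $u=0$, and its derivatives of each order $n\ge1$ add up to $O_\prec(1)$. Since $\eps'$ is arbitrary, the bound follows.

\section{}
\label{app3}

To prove (\ref{off}), we write the gas as a mixture of screened gases in smooth external fields. Say that the condition in (\ref{off}) holds for $a=1$. Put $s=R^{1-\delta/2}$ and $r=R^{1-\delta/4}$, so that $w\ll s\ll r\ll R$.

{\it Screening.} Choose a nonzero even smooth function $f_0$ supported in $[-1,1]$, with $0\le f_0\le1$ and $\hat f_0\ge0$. Set
\[
B_0(x)=[1-\theta(2x/r)]\,W''(|x|),\qquad B_1(x)=c_0s^{-2}f_0(x/s).
\]
Let $B$ be the periodization of $B_0+B_1$, and let $\mu=\int_0^NB$, so that $\mu\asymp1/s$. Define $\Upsilon$ on $(0,\infty)$ by $\Upsilon''=W''-B_0-B_1$ and $\Upsilon(x)=0$ for $x\ge r$. By (\ref{hyp}), $0\le\Upsilon''(x)\prec x^{-2}$.

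The difference between $W_N$ and the periodization of $\Upsilon(|x|)$ has second derivative $B-\mu\delta_0$ on the circle. Introduce the height function $h(x)=j-x+\frac12$ for $x_j\le x<x_{j+1}$. It satisfies $h'=\sum_j\delta_{x_j}-1$ and $\int_0^Nh^2=\sum_ju_j^2+N/12$; the second identity is familiar from the one-dimensional Coulomb gas \cite{Baxter}. Two integrations by parts give
\begin{equation}
H=\sum_{i=1}^N\sum_{i<j<i+N}\Upsilon(x_j-x_i)+\frac\mu2\sum_ju_j^2-\frac12\langle h,B*h\rangle+\text{const}.
\label{split}
\end{equation}

For $|p|\le1/s$ we have $\hat B_1(p)\ge c/s$, whereas $\hat B_0(p)\prec r^{-1}(1+r|p|)^{-M}$ for all $p$. Thus $\hat B$ can be negative only for $|p|>1/s$, where its negative part is negligible and rapidly decreasing. Replace $B$ in (\ref{split}) by the kernel $Q$ with $\hat Q=\max(\hat B,0)$. Since $|\hat h(p)|\le N/|p|$, this changes $H$ by a uniformly negligible amount.

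The last term of (\ref{split}) can now be decoupled by a real Hubbard--Stratonovich field. Let $\varphi=Q*h+\varphi_0$, where $\varphi_0$ is an independent Gaussian field of covariance $Q$. In this appendix $\bar u$ carries Lebesgue measure. The joint measure is invariant under relabelling, which sends $(h,\varphi)$ to $(h+1,\varphi+\mu)$. The unlabelled ensemble is obtained from any fundamental domain of this symmetry, and we choose the one where the spatial mean of $\varphi$ lies in $[0,\mu)$. By the Cameron--Martin formula, the conditional law $\nu_\varphi$ of the levels has the Hamiltonian
\begin{equation}
\sum_{i,j}\Upsilon(x_j-x_i)+\frac\mu2\sum_ju_j^2-\langle\varphi,h\rangle,\qquad
\langle\varphi,h\rangle=\text{const}-\sum_j\int_j^{x_j}\varphi .
\label{screened}
\end{equation}

By (\ref{rig}), $h$ differs from its spatial mean by $O_\prec(1)$. Also $\|B^{(k)}\|_1\prec s^{-1-k}$ and $\mathrm{Var}\,\varphi_0^{(k)}(x)\prec s^{-2-2k}$. Therefore $\sup|\varphi^{(k)}|\prec s^{-1-k}$. Discarding an event of negligible probability, we fix $\varphi$ with $\sup|\varphi^{(k)}|\le N^\eps s^{-1-k}$ for $0\le k\le M$.

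{\it The screened gas.} Call a field admissible if $|\varphi'|\le\mu/2$ and $|\varphi|\le\mu s^{1/2}$. We claim two facts for all admissible fields.

(i) Under $\nu_\varphi$, $\max_j|u_j|\prec s^{1/2}$.

(ii) Let $I$ be the support of the window around $y_1$, and let $F$ and $G$ have gradients bounded by a power of $N$. Suppose that $\partial_jF=0$ unless $x_j\in I$, and $\partial_jG=0$ unless $\mathrm{dist}(x_j,I)\ge R/8$. Then the covariance of $F$ and $G$ under $\nu_\varphi$ is negligible.

We prove both after a regularization. Multiply $\Upsilon''(x)$ by $1-\theta(x/\eps')$, set it to zero for $x<0$, keep $\Upsilon=0$ for $x\ge r$, and drop the ordering constraint. As $\eps'\to0$ the new potential tends to $\Upsilon$ for $x>0$ and to $+\infty$ for $x<0$. The measures and their moments converge, and the bounds below are uniform in $\eps'$.

The Hessian $\mathsf H$ of (\ref{screened}) is now bounded. It is the sum of a diagonal part, at least $\mu/2$, and a graph Laplacian with weights $c_{ij}=\Upsilon''(x_j-x_i)\ge0$. For real $F$, the Helffer--Sj\"ostrand formula \cite{HS} gives $\mathrm{Cov}(F,G)=\nu_\varphi[\xi\cdot\nabla G]$. Here the vector field $\xi$ satisfies, for every $H^1$ vector field $\xi'$,
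\begin{equation}
\nu_\varphi\Big[\sum_j\nabla\xi_j\cdot\nabla\xi'_j+\xi'\cdot\mathsf H\xi\Big]=\nu_\varphi[\xi'\cdot\nabla F].
\label{HS}
\end{equation}

Put $\xi_*=(2/\mu)\sup_{j,u}|\partial_jF|$. Testing (\ref{HS}) with $\xi'_j=(\xi_j-\xi_*)_+$, and likewise for $-\xi$, shows that $|\xi_j|\le\xi_*$. With $F=\langle\varphi,h\rangle$ this gives $|\partial_t\nu_{t\varphi}[u_j]|\le2s^{1/2}$ for $0\le t\le1$. At $t=0$ the mean of $u_j$ vanishes, by cyclic symmetry and the translation invariance of the pair term. Since $\mathsf H\ge\mu/2$, the argument leading to (\ref{BL}) gives
\begin{equation}
\|F-\nu_\varphi[F]\|_P\le CPs^{1/2}\,\big\|\,|\nabla F|\,\big\|_P .
\label{BL2}
\end{equation}
This proves (i).

The same proof applies if the pairs with $j-i>3r$ are removed from (\ref{screened}). The two Hamiltonians agree when $\max|u_j|\le r$, so by (i) the two measures differ negligibly. It is thus enough to prove (ii) with those pairs removed.

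We use a Combes--Thomas weight \cite{CT} which depends on positions. Put $\eta_j=\exp\{\min(\mathrm{dist}(x_j,I),R/8)/r\}$ and take $\xi'_j=\eta_j^2\xi_j$ in (\ref{HS}). Then
\[
\nabla\xi_j\cdot\nabla(\eta_j^2\xi_j)\ge-r^{-2}\eta_j^2\xi_j^2,\qquad
(\xi_i-\xi_j)(\eta_i^2\xi_i-\eta_j^2\xi_j)\ge-(\eta_i-\eta_j)^2|\xi_i\xi_j| .
\]
The weight $c_{ij}$ vanishes unless $|x_i-x_j|\le r$, and $c_{ij}(x_i-x_j)^2\prec1$. Hence $c_{ij}(\eta_i-\eta_j)^2\prec r^{-2}\eta_i\eta_j$. Each level belongs to at most $6r$ pairs, so all the negative terms together are $O_\prec(1/r)\sum_j\eta_j^2\xi_j^2$. They are absorbed by the diagonal, because $1/r\ll\mu$. Since $\eta_j=1$ wherever $\partial_jF\ne0$, we obtain
\[
\nu_\varphi\Big[\sum_j\eta_j^2\xi_j^2\Big]\le(4/\mu)^2\,\nu_\varphi\big[|\nabla F|^2\big].
\]
The covariance is therefore at most $N^Ce^{-R/8r}$, which proves (ii).

{\it Slow variation.} By (ii), $\nu_\varphi[\prod_aZ_a]$ equals $\nu_\varphi[Z_1]\,\nu_\varphi[\prod_{a\ne1}Z_a]$ up to a negligible error. Let $\tilde\varphi(x)=\theta(4(x-y_1)/R)\varphi(x)$. All fields on the segment from $\tilde\varphi$ to $\varphi$ are admissible. Along this segment, the derivative of the mean of $Z_1$ is its covariance with $\langle\varphi-\tilde\varphi,h\rangle$, which is negligible by (ii). It remains to bound $f(0)$, where
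\[
f(t)=\nu_{\tilde\varphi(\cdot+t)}\Big[\sum_j\zeta(x_j+t-y_1)e^{-i\omega_1x_j}\Big].
\]

The map $x_j\to x_{j+1}-1$ sends $h$ to $h(\cdot+1)$, and so carries $\nu_{\tilde\varphi}$ to $\nu_{\tilde\varphi(\cdot+1)}$. Consequently $f(n)=e^{i\omega_1n}f(0)$ for every integer $n$. Taking the $M$-th finite difference,
\begin{equation}
|e^{i\omega_1}-1|^M\,|f(0)|\le\sup_{0\le t\le M}|f^{(M)}(t)| .
\label{diff}
\end{equation}

The derivative $f^{(M)}$ is a finite sum of joint cumulants. Each involves a $t$-derivative of the observable, of some order $k_0$, and variables $L_{k_i}=\langle\tilde\varphi^{(k_i)}(\cdot+t),h\rangle$ with $k_i\ge1$ and $k_0+\sum_ik_i=M$. The first factor is $O(NR^{-k_0})$. By (i) the support of $\tilde\varphi$ contains $O_\prec(R)$ levels, so (\ref{BL2}) gives
\[
L_k-\nu_{\tilde\varphi(\cdot+t)}[L_k]\prec N^\eps(R/s)^{1/2}s^{-k}.
\]
It follows that $|f^{(M)}|\prec N(N^\eps R^{-1+3\delta/4})^M$. By hypothesis $|e^{i\omega_1}-1|\ge cR^{-1+\delta}$, so (\ref{diff}) yields $|f(0)|\prec N(N^\eps R^{-\delta/4})^M$. Since $R$ is a scale, we may take $\eps$ small and $M$ arbitrarily large. Averaging over $\varphi$ proves (\ref{off}).

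\end{document}
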